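# Productive chain conditions without weak compactness, and weak square without Souslin trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a strongly inaccessible cardinal $\kappa$ can fail to be weakly compact while every $\kappa$-cc poset is $\kappa$-Knaster, there are no $\kappa$-Souslin trees, and $\kappa\to[\kappa]^2_3$ holds. This answers negatively Todorcevic's question whether productivity of the chain condition characterizes weak compactness. We also show that GCH, $\square^*_{\aleph_\omega}$ and $\diamondsuit^+(\aleph_{\omega+1})$ can hold while there are no $\aleph_{\omega+1}$-Souslin trees. This answers a question of Schimmerling.

## 1. Introduction

Hayut, Rinot and You [HRY] construct $\kappa$-Souslin trees that add square sequences. They assume a proxy principle, which combines $\diamondsuit(\kappa)$, a coherent sequence of the kind that yields an Aronszajn tree, and a guessing requirement. Behind this line of work is a basic question: under GCH, does a failure of compactness at $\kappa$ already yield a $\kappa$-Souslin tree? We show that it does not, either at inaccessible cardinals or at successors of singular cardinals.

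### Inaccessible cardinals

In $L$, every regular uncountable cardinal that is not weakly compact carries a Souslin tree [Je]. A $\kappa$-Souslin tree is $\kappa$-cc and its square is not.

Todorcevic asked whether, for regular $\kappa>\aleph_1$, the $\kappa$-cc is productive only when $\kappa$ is weakly compact [To, Question 8.4.27]. A companion question asks whether $\kappa\to[\kappa]^2_\omega$ characterizes weak compactness among inaccessibles [To, Chapter 8].

Earlier results pointed towards positive answers. By work of Shelah, productivity fails at every successor cardinal above $\aleph_1$. Rinot proved that productivity at $\kappa>\aleph_1$ implies that every stationary subset of $\kappa$ reflects and that $\kappa$ is weakly compact in $L$. See [R1] for these results.

In the other direction, Cox and Lücke [CL] showed that the $\kappa$-*Knaster* property can be infinitely productive at an inaccessible that is not weakly compact. Their model is due to Kunen [Ku] and contains a $\kappa$-Souslin tree. To my knowledge, no model was known in which an inaccessible $\kappa$ is not weakly compact and carries no Souslin tree.

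Say that $\kappa$ has the **Sierpiński property** if for all $\theta<\kappa$ and $c:[\kappa]^2\to\theta$ there are $X\in[\kappa]^\kappa$, a linear order $\prec$ on $X$, and $k,l<\theta$ such that, for $\alpha<\beta$ in $X$,
$$c(\alpha,\beta)=\begin{cases}k&\text{if }\alpha\prec\beta,\\ l&\text{if }\beta\prec\alpha.\end{cases}$$

**Theorem A.** *If a weakly compact cardinal is consistent, then so is GCH together with a strongly inaccessible cardinal $\kappa$ that is not weakly compact and has the Sierpiński property. For any such $\kappa$:*

1. *Every colouring of $[\kappa]^2$ with fewer than $\kappa$ colours takes at most two values on some set of size $\kappa$. In particular, $\kappa\to[\kappa]^2_3$.*
2. *There are no $\kappa$-Souslin trees.*
3. *Every $\kappa$-cc poset is $\kappa$-Knaster, and every full-support product of fewer than $\kappa$ many $\kappa$-cc posets is $\kappa$-cc.*

The large cardinal hypothesis is optimal by [R1]. The number two in (1) is optimal because $\kappa$ is not weakly compact.

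### Successors of singular cardinals

Let $\lambda$ be singular and assume GCH. Jensen obtained a $\lambda^+$-Souslin tree from $\square_\lambda$, and Rinot [R2] obtained one from $\square(\lambda^+)$. Schimmerling [Sc] asked whether the weak square $\square^*_\lambda$ suffices.

Brodsky and Rinot proved that it suffices if there is a nonreflecting stationary subset of $E^{\lambda^+}_{\ne\operatorname{cf}\lambda}$ [BR1]. They also proved that the usual Prikry-type forcings for obtaining $\square^*_\lambda$ add Souslin trees [BR2].

**Theorem B.** *Assume GCH, let $\tau$ be an infinite regular cardinal, and suppose that there are $\tau$ many supercompact cardinals above $\tau$. Then in some forcing extension GCH holds and, for $\lambda=\tau^{+\tau}$,*

- *$\square^*_\lambda$ and $\diamondsuit^+(\lambda^+)$ hold, and*
- *there are no $\lambda^+$-Souslin trees.*

*For $\tau=\omega$ we have $\lambda=\aleph_\omega$.*

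Thus the proxy principle used in [HRY] does not follow from GCH, weak square and $\diamondsuit^+$. Also, the nonreflection hypothesis of [HRY, Corollary 4.7(1)] cannot be dropped. We do not settle whether GCH implies the existence of an $\aleph_2$-Souslin tree.

Theorem A is proved in Sections 2–3 and Theorem B in Sections 4–5. The two proofs are independent.

### Sources and conventions

The proof of Theorem A builds on Kunen's method of destroying and resurrecting weak compactness [Ku]. The new device is an iteration of generic trees whose nodes are labelled by conditions in the current resurrecting forcing. The selection of a pair of colours in Section 3.3 resembles the arguments used for Galvin's problem; compare [RT].

The proof of Theorem B draws on the threading arguments of [CFM], the narrowing step of [MS], the promises of [AS], and the tree partition argument of [RS].

We write $q\le p$ when $q$ is stronger than $p$. A poset is *$\mu$-closed* if decreasing sequences of length $<\mu$ have lower bounds. It is *$\mu$-distributive* if every intersection of fewer than $\mu$ dense open sets is dense. "Inaccessible" means strongly inaccessible.

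## 2. Consequences of the Sierpiński property

Let $\kappa$ be inaccessible with the Sierpiński property. Clause (1) of Theorem A is immediate.

**Proof of (2).** This is the classical colouring argument. Suppose that $U$ is a $\kappa$-Souslin tree. Recursively choose nodes $u_\alpha$ for $\alpha<\kappa$, each with two incomparable extensions $u^0_\alpha,u^1_\alpha$, so that $u_\alpha$ is higher than all nodes chosen earlier. Let $c(\alpha,\beta)=i$ if $u^i_\alpha\le_Uu_\beta$, and let $c(\alpha,\beta)=2$ if there is no such $i$.

Let $X\in[\kappa]^\kappa$. Colour $2$ occurs on $X$ because $U$ has no chain of size $\kappa$. Take a maximal antichain among the nodes that are not $\le_U$ any $u_\beta$ with $\beta\in X$. Choose $\alpha\in X$ with $u_\alpha$ higher than all its members. Then every extension of $u_\alpha$ is $\le_U$ some $u_\beta$ with $\beta\in X$. So colours $0$ and $1$ also occur on $X$, contradicting (1). ∎

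**Proof of (3).** Let $\langle p_\alpha:\alpha<\kappa\rangle$ be conditions in a $\kappa$-cc poset, and colour pairs according to compatibility. It suffices to find a homogeneous set of size $\kappa$. Suppose there is none. Then there are $X\in[\kappa]^\kappa$ and a linear order $\prec$ on $X$ such that, for $\alpha<\beta$ in $X$,
$$p_\alpha\perp p_\beta\iff\alpha\prec\beta.$$
Moreover, there is no set of size $\kappa$ on which $\prec$ agrees with $<$, and none on which it agrees with $>$.

Call a $\prec$-convex set *large* if it has size $\kappa$. Every large set $I$ splits into two large sets. Otherwise each point of $I$ has fewer than $\kappa$ points of $I$ on one side, and we could recursively choose a monotone $\kappa$-sequence.

Start with $X$ and split repeatedly. At limit stages, take intersections and discard those of size $<\kappa$. Since $\kappa$ is inaccessible, fewer than $\kappa$ points have been discarded by any stage below $\kappa$. We obtain a $\kappa$-tree of large sets in which every node splits. By (2) it has an antichain of size $\kappa$. So there are $\kappa$ pairwise disjoint large sets.

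For each such set $I$, the $\kappa$-cc gives a condition $q_I$ each of whose extensions is compatible with $p_\alpha$ for $\kappa$ many $\alpha\in I$. Suppose that $I\prec J$ and $q\le q_I,q_J$. Choose $\alpha\in I$ and $q'\le q,p_\alpha$. Then choose $\beta\in J$ with $\beta>\alpha$ and $p_\beta$ compatible with $q'$. This contradicts $\alpha\prec\beta$. Hence the $q_I$ form an antichain of size $\kappa$, a contradiction.

So every $\kappa$-cc poset is $\kappa$-Knaster, and the product of two such posets is $\kappa$-cc. Given an antichain of size $\kappa$ in a product of fewer than $\kappa$ factors, colour each pair by a coordinate where it is incompatible. By (1) we get an antichain of size $\kappa$ in a product of at most two factors, which is impossible. ∎

## 3. Forcing the Sierpiński property

Work in a model $V$ of GCH in which $\kappa$ is inaccessible and $\operatorname{Add}(\kappa,1)$ forces that $\kappa$ is weakly compact. Such a model is obtained from a weakly compact cardinal in $L$ by the standard Easton-support preparation [Ku, §3]. We use the standard fact that every atomless $\kappa$-closed poset of size $\kappa$ is forcing equivalent to $\operatorname{Add}(\kappa,1)$.

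### 3.1 The iteration

A *stump of height $\delta<\kappa$* is a nonempty set $t\subseteq2^{\le\delta}$, closed under initial segments, in which every node extends to a node of length $\delta$. The nodes of length $\delta$ are its *top nodes*.

An *$\alpha$-vector* is a function $r$ with domain in $[\alpha\times\kappa]^{<\kappa}$ and values in $2^{<\kappa}$. Its values are its *entries*. Put $r'\le r$ if $\operatorname{dom}r'\supseteq\operatorname{dom}r$ and $r'(x)\supseteq r(x)$ for all $x\in\operatorname{dom}r$. Unions of decreasing sequences of vectors are taken coordinatewise.

We define posets $P_\alpha$ for $\alpha\le\kappa^+$. A generic filter $G_\alpha$ will add trees $S_\xi\subseteq2^{<\kappa}$ for $\xi<\alpha$. In $V[G_\alpha]$, let $R_\alpha$ be the poset of $\alpha$-vectors $r$ such that $r(\xi,n)\in S_\xi$ for all $(\xi,n)\in\operatorname{dom}r$.

A *splitting pair* for $R_\alpha$ consists of a condition $g\in R_\alpha$ and a binary relation $\lhd$ on $R_\alpha$ such that:

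- if $h_0\lhd h_1$, $h_0'\le h_0$ and $h_1'\le h_1$, then $h'_0\lhd h'_1$;
- every $h\le g$ has extensions $h_0,h_1$ with $h_0\lhd h_1$.

We do not require $\lhd$ to be irreflexive, so $(\emptyset,R_\alpha\times R_\alpha)$ is a splitting pair.

At each stage $\xi$ we fix a $P_\xi$-name $(\dot g_\xi,\dot\lhd_\xi)$ for a splitting pair for $R_\xi$. At stage $0$, where $R_0=\{\emptyset\}$, we use the trivial pair. The other choices are made in Section 3.3. Until then they are arbitrary.

A condition in $P_\alpha$ is a function $p$ with domain in $[\alpha]^{<\kappa}$. Each value $p(\xi)$ is a pair $(t,\ell)=(t^p_\xi,\ell^p_\xi)$ satisfying the following.

- **(P1)** $t$ is a stump, and $\ell$ assigns to each $s\in t$ a $\xi$-vector, its *label*. If $s\subseteq s'$ then $\ell(s')\le\ell(s)$. Every entry of $\ell(s)$ is at least as long as $s$.
- **(P2)** Every label fits $p$. Here a vector $r$ *fits* $p$ if $\eta\in\operatorname{dom}p$ and $r(\eta,n)\in t^p_\eta$ for all $(\eta,n)\in\operatorname{dom}r$.
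- **(P3)** $p{\restriction}\xi$ belongs to $P_\xi$ and forces that $\ell(\emptyset)\le\dot g_\xi$. It also forces $\ell(s^\frown0)\mathrel{\dot\lhd_\xi}\ell(s^\frown1)$ whenever both $s^\frown 0$ and $s^\frown 1$ lie in $t$.

A condition is strengthened by enlarging its domain and end-extending its labelled stumps.

If $q\le p{\restriction}\xi$ in $P_\xi$, then $q\cup p{\restriction}[\xi,\alpha)$ is a condition. So $P_\xi$ is a complete suborder of $P_\alpha$. Let $(S_\xi,\ell_\xi)$ be the union of the $\xi$-th coordinates of the conditions in the generic filter.

Let $E_\alpha$ be the set of pairs $(p,r)$ where $p\in P_\alpha$ and $r$ is an $\alpha$-vector fitting $p$, ordered coordinatewise. Call $(p,r)$ *full of height $\delta$* if, for each $\xi\in\operatorname{dom}p$, the stump $t^p_\xi$ has height $\delta$ and its top nodes are exactly the entries of the form $r(\xi,n)$.

**Lemma 3.1.** *Every $(p,r)\in E_\alpha$ has a full extension of any sufficiently large height $\delta<\kappa$.*

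*Proof.* Extend every stump to height $\delta$ by appending zeros to its top nodes. For each old top node $s$, extend every entry of its label to a top node of the appropriate new stump. Use the resulting vector to label all new nodes above $s$. No new splitting occurs, so (P3) is preserved. Finally, extend the entries of $r$ to top nodes and add entries listing the remaining top nodes. ∎

Now let $\langle(p_i,r_i):i<\mu\rangle$ be a decreasing sequence of full conditions, where $\mu<\kappa$ is a limit ordinal. Suppose that their heights are strictly increasing with supremum $\delta$. Let $(t_\xi^-,\ell_\xi^-)$ be the union of the $\xi$-th coordinates, and let $r^*$ be the union of the $r_i$.

A *branch* of $t^-_\xi$ is a $b\in2^\delta$ all of whose proper initial segments lie in $t^-_\xi$. Give such a branch the label $\bigcup_{\gamma<\delta}\ell^-_\xi(b{\restriction}\gamma)$. By (P1) and (P2), the $(\eta,n)$-entry of this label, if present, is a branch of $t^-_\eta$.

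Let $\langle B_\xi\rangle$ be the least family of sets of branches such that:

- every entry $r^*(\xi,n)$ lies in $B_\xi$;
- if $b\in B_\xi$, then every $(\eta,n)$-entry of its label lies in $B_\eta$.

**Lemma 3.2.** *The labelled stumps $t^-_\xi\cup B_\xi$ form a condition $p^*$, and $(p^*,r^*)$ is a lower bound for the sequence.*

*Proof.* By fullness, every node of $t^-_\xi$ lies below some $r^*(\xi,n)$. So these sets are stumps, and (P1) holds. Clause (P2) holds by the closure of the family $\langle B_\xi\rangle$. By induction on $\xi$, $p^*{\restriction}\xi$ is a condition below every $p_i{\restriction}\xi$. It therefore forces (P3) at $\xi$, since no new instance of (P3) arises at the limit level $\delta$. ∎

In $V[G_\xi]$, let $Q_\xi$ be the poset of pairs $(t,\ell)$ that satisfy (P1), have labels in $R_\xi$, and satisfy the two statements forced in (P3). It is ordered by end-extension.

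**Lemma 3.3.**

1. *$P_\alpha$ is $\kappa$-distributive and $\kappa^+$-cc. Each $S_\xi$ is a $\kappa$-tree in which every node has extensions of all greater lengths below $\kappa$.*
2. *$(S_\xi,\ell_\xi)$ is $Q_\xi$-generic over $V[G_\xi]$.*
3. *In $V[G_\alpha]$, both $R_\alpha$ and $R_\alpha\times R_\alpha$ are $\kappa$-distributive.*
4. *If $0<\alpha<\kappa^+$, then $R_\alpha$ forces over $V[G_\alpha]$ that $\kappa$ is weakly compact.*

*Proof.* The full conditions form a dense $\kappa$-closed subset of $E_\alpha$. Indeed, if the heights in a decreasing sequence are eventually constant, we take the union. Otherwise we use Lemmas 3.2 and 3.1. The map $(p,r)\mapsto p$ is a projection, so $P_\alpha$ is $\kappa$-distributive.

We have $|P_\alpha|,|E_\alpha|\le\kappa$ for $\alpha<\kappa^+$. If two conditions agree on their common domain, their union is a condition. So the $\Delta$-system lemma gives the $\kappa^+$-cc.

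By distributivity, any set of fewer than $\kappa$ elements of $R_\xi$ lies in $V$, and its members all fit a single condition in $G_\xi$. Applying this to $g_\xi$ shows that the conditions with $\xi$ in their domain are dense. With Lemma 3.1, this completes (1). Applying it to the labels of an element of $Q_\xi$ gives (2). It also shows that $E_\alpha$ is dense in $P_\alpha*\dot R_\alpha$.

If $\dot O$ names a dense open subset of $R_\alpha$, then $\{(p,r):p\Vdash r\in\dot O\}$ is dense open in $E_\alpha$. So $R_\alpha$ is $\kappa$-distributive. Splitting $\kappa$ into two halves shows that $R_\alpha\times R_\alpha\cong R_\alpha$. This gives (3).

Finally, for $0<\alpha<\kappa^+$ the poset $E_\alpha$ is atomless, because the stump at coordinate $0$ can always be extended in incompatible ways. Hence $E_\alpha$ is equivalent to $\operatorname{Add}(\kappa,1)$, which gives (4). ∎

Since $|P_{\kappa^+}|=\kappa^+$, the forcing preserves cofinalities, GCH and the inaccessibility of $\kappa$.

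### 3.2 The first tree remains Aronszajn

An *address at $\xi$* is a finite sequence $\pi=\langle(\xi_1,n_1),\dots,(\xi_m,n_m)\rangle$ with $\xi>\xi_1>\dots>\xi_m=0$. At $\xi=0$ the only address is the empty one.

For $s\in S_\xi$ we define $s^\pi\in S_0$ by following labels:
$$s^\emptyset=s,\qquad s^{(\eta,n)^\frown\pi'}=\big(\ell_\xi(s)(\eta,n)\big)^{\pi'}.$$
It is undefined if a required entry is missing. When defined, $s^\pi$ is at least as long as $s$. In that case $u^\pi$ is defined and extends $s^\pi$ for every $u\supseteq s$ in $S_\xi$.

**Lemma 3.4.** *If $s^\pi$ is defined, then $s$ has extensions $s_0,s_1\in S_\xi$ such that $s_0^\pi$ and $s_1^\pi$ are incomparable.*

*Proof.* We use induction on $\xi$ and a density argument in $Q_\xi$. Let $(t,\ell)\in Q_\xi$ have height $\delta$, with $s\in t$ and $s^\pi$ defined. We may assume that $s$ is a top node. Choose $h_0\lhd h_1$ below $\ell(s)$.

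Suppose that $\xi>0$ and $\pi=(\eta,n)^\frown\pi'$. By induction, $h_0(\eta,n)$ has two extensions with incomparable $\pi'$-images. Extend $h_1(\eta,n)$ until its $\pi'$-image is longer than both. That image is then incomparable with at least one of the two. So, after strengthening $h_0$ and $h_1$, we may assume that $h_0(\eta,n)^{\pi'}$ and $h_1(\eta,n)^{\pi'}$ are incomparable. If $\xi=0$, this step is unnecessary.

Add $s^\frown0$ and $s^\frown1$ with labels $h_0$ and $h_1$. Give every other top node one successor with the same label. Lengthen the entries of the new labels beyond $\delta$. This extension forces the conclusion. ∎

**Lemma 3.5.** *$S_0$ has no cofinal branch in $V[G_{\kappa^+}]$.*

*Proof.* Suppose that $p$ forces $\dot b\in2^\kappa$ to be a cofinal branch. Let $(q,r)\in E_{\kappa^+}$ with $q\le p$. By (P2), the nodes $r(\xi,n)^\pi$ are computed from $q$, and they are defined for fewer than $\kappa$ triples $(\xi,n,\pi)$. For each such triple, Lemma 3.4 shows that
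$$\{(q',r'):q'\Vdash r'(\xi,n)^\pi\not\subseteq\dot b\}$$
is dense open below $(q,r)$.

We can therefore build a decreasing sequence of full conditions $(p_m,r_m)$, $m<\omega$, with $p_0\le p$ and strictly increasing heights $\delta_m$, such that:

- $p_{m+1}$ decides $\dot b{\restriction}\delta_m$;
- $p_{m+1}\Vdash r_{m+1}(\xi,n)^\pi\not\subseteq\dot b$ whenever $r_m(\xi,n)^\pi$ is defined.

Let $\delta=\sup_m\delta_m$, and let $b^*\in2^\delta$ be the union of the decided values. Take the lower bound $p^*$ from Lemma 3.2.

By the minimality of $\langle B_\xi\rangle$, every member of $B_0$ is the union of the nodes $r_m(\xi,n)^\pi$ over all large $m$, for some fixed triple $(\xi,n,\pi)$. Hence $b^*\notin B_0$. But $p^*$ forces both that $\dot b{\restriction}\delta=b^*$ and that $B_0$ is level $\delta$ of $S_0$. This is a contradiction. ∎

So $\kappa$ is not weakly compact in the final model, whichever splitting pairs are used.

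### 3.3 Treating one colouring

**Proposition 3.6.** *Let $0<\xi<\kappa^+$ and $\theta<\kappa$, and let $c:[\kappa]^2\to\theta$ belong to $V[G_\xi]$. There is a splitting pair for $R_\xi$ such that the resulting poset $Q_\xi$ forces the conclusion of the Sierpiński property for $c$.*

*Proof.* Work in $V[G_\xi]$ and write $R=R_\xi$.

Recall that if $\kappa$ is weakly compact, $Y\in[\kappa]^\kappa$, and $F_\zeta:\kappa\to\nu$ for $\zeta<\kappa$, where $\nu<\kappa$, then every $F_\zeta$ is eventually constant on a single set in $[Y]^\kappa$. To see this, consider the tree of those $\sigma\in\nu^{<\kappa}$ for which $\kappa$ many $y\in Y$ satisfy $F_\zeta(y)=\sigma(\zeta)$ for all $\zeta\in\operatorname{dom}\sigma$. Take a cofinal branch and diagonalize.

By Lemma 3.3(4) there are $R$-names $\dot Y_0$ for an unbounded subset of $\kappa$ and $\dot f$ for a function $\kappa\to\theta$ such that it is forced that
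$$\text{for every }i<\kappa,\quad c(i,j)=\dot f(i)\text{ for all sufficiently large }j\in\dot Y_0.$$
For $h\in R$ and $k<\theta$, put
$$M(h,k)=\{j<\kappa:\text{some }h'\le h\text{ forces }\dot f(j)=k\}.$$
These sets shrink as $h$ is strengthened, and $\bigcup_{k<\theta}M(h,k)=\kappa$.

There are at most $\kappa$ such sets. So a second use of weak compactness gives a name $\dot Y$ for an unbounded subset of $\dot Y_0$ that, modulo a bounded set, is contained in or disjoint from each $M(h,k)$. Write $\subseteq^*$ for inclusion modulo a bounded set, and define
$$g\to_kh\iff\text{for every }h'\le h,\quad g\Vdash\dot Y\subseteq^*M(h',k).$$
This relation persists when $g$ and $h$ are strengthened.

**Claim 1.** *The pairs $(g,h)$ such that $g\to_kh$ for some $k$ are dense in $R\times R$.*

Let $O_k$ consist of the pairs $(g,h)$ such that either $g\to_kh$, or $g$ forces $\dot Y\cap M(h,k)$ to be bounded. By the choice of $\dot Y$, this set is dense open. So $\bigcap_{k<\theta}O_k$ is dense, by Lemma 3.3(3). A pair in this intersection cannot satisfy the second alternative for every $k$, since $\dot Y$ is forced to be unbounded. This proves Claim 1.

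Write $h_0\lhd_{k,l}h_1$ if $h_0\to_kh_1$ and $h_1\to_lh_0$. By two applications of Claim 1, every $h\in R$ has extensions with $h_0\lhd_{k,l}h_1$ for some $k,l$.

For fixed $(k,l)$, the set of $h$ having no such pair of extensions is open. These open sets have empty intersection, so by distributivity one of them is not dense. Hence there are $g$, $k$ and $l$ such that $(g,\lhd_{k,l})$ is a splitting pair. We use this pair. Write $\lhd$ for $\lhd_{k,l}$, and let $(S,\ell)$ be the generic labelled tree.

**Claim 2.** *For unboundedly many $\delta<\kappa$ there are $z\in2^{\delta+1}\setminus S$ with $z{\restriction}\delta\in S$, and $j\in(\delta,\kappa)$, such that:*

- **(a)** *if $i<\delta$ and $\ell(z{\restriction}\delta)\Vdash\dot f(i)=m$, then $c(i,j)=m$;*
- **(b)** *for every $u\in S$ of length $\delta+1$, the label $\ell(u)$ forces $\dot f(j)=k$ if $z<_{\rm lex}u$, and forces $\dot f(j)=l$ if $u<_{\rm lex}z$.*

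*Here $\Vdash$ is the forcing relation of $R$ over $V[G_\xi]$.*

Let $(t,\ell)\in Q_\xi$ have height $\delta$. We extend it so as to produce witnesses at $\delta$. Note that $\ell(u)\lhd\ell(u')$ for any top nodes $u<_{\rm lex}u'$.

Fix a top node $s$, and choose $g_0\lhd g_1$ below $\ell(s)$. Put $h_s=g_1$, and put $h_u=\ell(u)$ for the other top nodes $u$. Let $k_u=k$ if $s\le_{\rm lex}u$, and let $k_u=l$ otherwise. Then $g_0\to_{k_u}h_u$ for every top node $u$.

There are fewer than $\kappa$ top nodes. So $g_0$ forces that all sufficiently large $j\in\dot Y$ belong to every $M(h_u,k_u)$ and satisfy $c(i,j)=\dot f(i)$ for all $i<\delta$. Fix a $j>\delta$ that some extension of $g_0$ forces to have these properties. Since $g_0\le\ell(s)$, clause (a) holds with $z=s^\frown0$.

For each top node $u$, choose $h'_u\le h_u$ forcing $\dot f(j)=k_u$, with all entries longer than $\delta$. Give $u$ the single successor $u^\frown1$, with label $h'_u$. This extension omits $z$ and satisfies (b). Claim 2 follows by genericity.

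Now choose witnesses $(\delta_\iota,z_\iota,j_\iota)$ for $\iota<\kappa$ so that $j_\iota<\delta_{\iota'}$ whenever $\iota<\iota'$. For $\iota<\iota'$, the node $u=z_{\iota'}{\restriction}(\delta_\iota+1)$ lies in $S$, so it differs from $z_\iota$. Also $\ell(z_{\iota'}{\restriction}\delta_{\iota'})\le\ell(u)$. Clause (b) at $\iota$ and clause (a) at $\iota'$ give
$$c(j_\iota,j_{\iota'})=\begin{cases}k&\text{if }z_\iota<_{\rm lex}z_{\iota'},\\ l&\text{if }z_{\iota'}<_{\rm lex}z_\iota.\end{cases}$$
Take $X=\{j_\iota:\iota<\kappa\}$, ordered according to the lexicographic order of the $z_\iota$. ∎

**Proof of Theorem A.** By the $\kappa^+$-cc, every colouring of $[\kappa]^2$ in the final model appears in some $V[G_\xi]$ with $\xi<\kappa^+$. By GCH, standard bookkeeping lets us treat each of them at some later stage, using Proposition 3.6. The witnesses persist to the final model, so $\kappa$ has the Sierpiński property there. By Lemma 3.5 it is not weakly compact. Clauses (1)–(3) were proved in Section 2. ∎

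## 4. A criterion for the absence of Souslin trees at $\lambda^+$

In this section $\lambda$ is a singular strong limit cardinal, $\tau=\operatorname{cf}\lambda$, $\kappa=\lambda^+=2^\lambda$, and $H=H(\kappa)$. A subset of $\kappa$ is *closed* if it contains all its limit points below $\kappa$. The set of these limit points is denoted $\operatorname{acc}(c)$.

### 4.1 The hypotheses

A *frame* is a weakly $\subseteq$-increasing sequence $\langle M_\delta:\delta<\kappa\rangle$ of transitive elementary submodels of $H$ of size $\lambda$, with $\delta\in M_\delta$. A closed set $c$ is *captured* if $c\cap\delta\in M_\delta$ for every $\delta\in\operatorname{acc}(c)$.

A captured set with maximum $\gamma$ belongs to $M_\gamma$. Also, closed subsets of captured sets of size $<\lambda$ are captured. This is because $\lambda$ is a strong limit, so $\mathcal P(x)\subseteq M_\delta$ whenever $x\in M_\delta$ has size $<\lambda$.

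Let $\theta<\lambda$ be regular and uncountable. A nonempty poset $P\subseteq H$ with a function $\operatorname{ht}:P\to\kappa$ is *$\theta$-tame* if:

- every condition has extensions of arbitrarily large height;
- a decreasing sequence of limit length $<\theta$ has a lower bound whenever its heights are strictly increasing with supremum $\delta$ and the sequence belongs to $M_\delta$.

Let $Z\subseteq\kappa$ be unbounded. A *$\theta$-system on $Z$* is a $\theta$-tame poset $P$ together with unbounded sets $Z_p\subseteq Z$, for $p\in P$, such that $Z_q\subseteq Z_p$ whenever $q\le p$. A condition $p$ *decides* $A\subseteq\kappa$ if $Z_p\subseteq A$ or $Z_p\cap A=\emptyset$.

We consider three properties of a frame.

- **(W)** Every limit ordinal $\delta<\kappa$ is a limit point of a captured set of size $<\lambda$.
- **(D)** For every $A\subseteq\kappa$ there is a captured club $C$ such that $A\cap\delta\in M_\delta$ for all $\delta\in\operatorname{acc}(C)$.
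- **(C)** For every regular uncountable $\theta<\lambda$, every unbounded $Z\subseteq\kappa$, and every family $\mathcal A$ of at most $\kappa$ subsets of $\kappa$, there is a $\theta$-system on $Z$ in which each $A\in\mathcal A$ is decided by a dense set of conditions.

Property (D) implies $\diamondsuit^+(\kappa)$. Property (W) implies $\square^*_\lambda$: at $\delta$, take all sets $c\cap\delta$ where $c$ is captured, $|c|<\lambda$ and $\delta\in\operatorname{acc}(c)$.

**Theorem 4.1.** *If some frame satisfies (W), (D) and (C), then there are no $\kappa$-Souslin trees.*

Fix such a frame for the rest of the section.

**Lemma 4.2.** *For every $F:H\to H$ there is a club $C$ such that the sequence $z=\langle z_\gamma:\gamma\in C\rangle$ defined by $z_\gamma=F(\gamma,z{\restriction}\gamma)$ has these properties:*

1. *$z{\restriction}\delta\in M_\delta$ for every $\delta\in\operatorname{acc}(C)$;*
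2. *every ordinal in the transitive closure of $z_\gamma$ is below $\min(C\setminus(\gamma+1))$.*

*Proof.* Fix a bijection $e:\kappa\to H$ and put $N_\delta=e[\delta]$. Let $E$ be a club of ordinals $\delta$, closed under Gödel pairing, such that $N_\delta$ is a transitive elementary submodel of $(H,\in,F)$, $N_\delta\cap\kappa=\delta$, and $M_\beta\subseteq N_\delta$ for all $\beta<\delta$.

Code $E$ and the relations $e(\alpha)\in e(\beta)$ and $F(e(\alpha))=e(\beta)$ into one subset of $\kappa$. Apply (D), and let $C$ be the intersection of the resulting club with $E$. For $\delta\in\operatorname{acc}(C)$, the model $M_\delta$ contains $C\cap\delta$. By taking a transitive collapse, it also contains $F{\restriction}N_\delta$.

For $\gamma\in C$, let $\gamma'$ be the next point of $C$. We show by induction that $z{\restriction}\gamma\in N_{\gamma'}$, and hence $z_\gamma\in N_{\gamma'}$. The initial and successor steps follow by elementarity. If $\gamma\in\operatorname{acc}(C)$, all earlier arguments of $F$ lie in $N_\gamma$. So $z{\restriction}\gamma$ is definable from $C\cap\gamma$ and $F{\restriction}N_\gamma$, and it lies in $M_\gamma\subseteq N_{\gamma'}$. Both conclusions follow. ∎

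In applications, $F$ chooses objects meeting stated requirements if such objects exist, and otherwise returns $\emptyset$. We always record in $z_\gamma$ the heights of the conditions chosen at $\gamma$. These heights are then below the next point of $C$.

**Lemma 4.3.** *A full-support product of at most $\lambda$ many $\theta$-tame posets is $\theta$-distributive.*

*Proof.* Let $x$ be a condition and let $\langle O_i:i<\eta\rangle$ be dense open sets, where $\eta<\theta$ is a limit ordinal. Apply Lemma 4.2 to the following rule. At the $i$-th point $\gamma$ of $C$, for $i<\eta$, choose a member of $O_i$ below $x$ and all earlier choices, with every coordinate of height at least $\gamma$.

At a limit stage $i\le\eta$, with associated point $\gamma$, each coordinate sequence lies in $M_\gamma$ and has strictly increasing heights cofinal in $\gamma$. So it has a lower bound. Thus the construction continues, and it ends with a condition in $\bigcap_{i<\eta}O_i$. ∎

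### 4.2 A family of systems

Suppose towards a contradiction that $U\subseteq H$ is a $\kappa$-Souslin tree. List its $\beta$-th level as $\langle u^i_\beta:i<\lambda\rangle$, allowing repetitions, and put $u_\beta[K]=\{u_\beta^i:i\in K\}$.

A set $x$ of nodes *avoids* $a\subseteq U$ if no member of $a$ is $\le_U$ a member of $x$. For unbounded $Z\subseteq\kappa$ and nonempty bounded $K\subseteq\lambda$, define
$$\begin{aligned}L(Z,K)&=\{a\in[U]^{\le\lambda}:u_\beta[K]\text{ avoids }a\text{ for unboundedly many }\beta\in Z\},\\ I(Z,K)&=\{a\in[U]^{\le\lambda}:u_\beta[K]\text{ avoids }a\text{ for all sufficiently large }\beta\in Z\}.\end{aligned}$$
For a condition $p$ in a system on $Z$, put
$$I^K_p=I(Z_p,K),\qquad L^K_p=\bigcup_{q\le p}I^K_q.$$
Note that $L_p^K\subseteq L(Z,K)$.

**Lemma 4.4.** *$\{v\}\in L(Z,K)$ for all but at most $\lambda$ nodes $v$.*

*Proof.* An exceptional node lies below a member of $u_\beta[K]$ for all sufficiently large $\beta\in Z$. So the exceptional nodes form a downward closed subtree whose levels have size at most $|K|<\lambda$. By Kurepa's lemma [Ka, §7], a tree of height $\lambda^+$ with all levels of size $<\lambda$ has a cofinal branch. Hence this subtree has height $<\kappa$. ∎

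Fix an increasing sequence of cardinals $\langle\lambda_k:k<\tau\rangle$ cofinal in $\lambda$, with $\lambda_0\ge\tau$. Put $\theta_k=(2^{\lambda_k})^+$. A *triple* will mean a tuple $(k,Z,K)$ with $k<\tau$, $Z$ unbounded in $\kappa$, and $\emptyset\ne K\subseteq\lambda_k$.

**Proposition 4.5.** *There is a nonempty set $\mathcal G$ of triples such that each $(k,Z,K)\in\mathcal G$ has a $\theta_k$-system on $Z$ with the following property. For every condition $p$ and for unboundedly many $l<\tau$, some $(l,Z',K')\in\mathcal G$ satisfies $L(Z',K')\subseteq L^K_p$.*

*Proof.* Suppose not.

**Step 1: ranks.** Start with all triples. Repeatedly remove those that lack the stated property relative to the triples remaining, and take intersections at limit stages. Every triple is removed at some ordinal stage $\rho(k,Z,K)$.

The restriction of a system below a condition is again a system. So, for any triple $(k,Z,K)$ and any $\theta_k$-system on $Z$, the following holds for a dense open set of conditions $p$:

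> $(*)$ For all sufficiently large $l<\tau$, every triple $(l,Z',K')$ with $L(Z',K')\subseteq L^K_p$ satisfies $\rho(l,Z',K')<\rho(k,Z,K)$.

For $i<\lambda$, $\gamma<\kappa$ and $K'\subseteq\lambda$, let
$$A(i,\gamma,K')=\{\beta\in[\gamma,\kappa):\text{the least }j\text{ with }u^j_\gamma\le_Uu^i_\beta\text{ lies in }K'\}.$$
There are at most $\kappa$ such sets. For each $k$ and each unbounded $Z$, use (C) to fix a $\theta_k$-system $P_{k,Z}$ on $Z$ in which each of them is densely decided. By Lemma 4.3, choose $p_{k,Z}\in P_{k,Z}$ satisfying $(*)$ for all nonempty $K\subseteq\lambda_k$ at once.

**Step 2: choosing the unbounded sets.** For $k<l<\tau$, let $\mathcal R(k,Z,l,\gamma)$ be the set of pairs $(K,K')\in\mathcal P(\lambda_k)\times\mathcal P(\lambda_l)$ such that some $q\le p_{k,Z}$ satisfies
$$Z_q\subseteq A(i,\gamma,K')\quad\text{for all }i\in K.$$
If $Z$ is bounded, let this relation be empty.

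Define partitions of $\kappa$ by recursion on $l<\tau$. Two ordinals $\gamma,\gamma'$ lie in the same piece at stage $l$ if, for every $k<l$, they lie in the same piece $Z$ at stage $k$ and $\mathcal R(k,Z,l,\gamma)=\mathcal R(k,Z,l,\gamma')$.

A piece at stage $l$ is determined by at most $\tau$ subsets of $\mathcal P(\lambda_l)^2$, so there are fewer than $\lambda$ such pieces. Hence some $\gamma^*<\kappa$ lies in no bounded piece at any stage. Let $Z^k$ be its piece at stage $k$, and put $\mathcal R_{k,l}=\mathcal R(k,Z^k,l,\gamma^*)$.

Suppose that $(K,K')\in\mathcal R_{k,l}$, with both sets nonempty, and let $a\in L(Z^l,K')$. Choose $\gamma\in Z^l$ above the heights of all members of $a$ such that $u_\gamma[K']$ avoids $a$. Since $\gamma\in Z^l$, some $q$ witnesses that $(K,K')\in\mathcal R(k,Z^k,l,\gamma)$. For $\beta\in Z_q$, every node of $u_\beta[K]$ extends a node of $u_\gamma[K']$. So $a\in I_q^K$.

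We have shown that $L(Z^l,K')\subseteq L^K_{p}$ for $p=p_{k,Z^k}$. By $(*)$ we obtain:

> $(**)$ Given $k$ and a nonempty $K\subseteq\lambda_k$, for all sufficiently large $l$, every nonempty $K'$ with $(K,K')\in\mathcal R_{k,l}$ satisfies $\rho(l,Z^l,K')<\rho(k,Z^k,K)$.

**Step 3: a contradiction in a generic extension.** Call the current universe $V$. Let $\langle G_k:k<\tau\rangle$ be generic for the full-support product of the posets $P_{k,Z^k}$ below the conditions $p_{k,Z^k}$. By Lemma 4.3, $V[\langle G_l:l\ge k\rangle]$ has no new sequences of length $2^{\lambda_k}$ of elements of $V$.

For $i<\lambda_k$, let
$$E_{k,i}=\{K'\in\mathcal P(\lambda)^V:Z_q\subseteq A(i,\gamma^*,K')\text{ for some }q\in G_k\}.$$
By distributivity, any family in $V$ of at most $2^{\lambda_k}$ sets $A(i,\gamma^*,K')$ is decided by a single member of $G_k$. This has two consequences.

- $E_{k,i}$ is an ultrafilter on $\mathcal P(\lambda)^V$ closed under intersections of $2^\tau$ sets. In particular, there is $w(k,i)\in[k,\tau)$ with $\lambda_{w(k,i)}\in E_{k,i}$.
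- Suppose that $k<l$, that $K\subseteq\lambda_k$ and $K'\subseteq\lambda_l$ lie in $V$, and that $K'\in E_{k,i}$ for all $i\in K$. Then $(K,K')\in\mathcal R_{k,l}$.

Let $r$ range over the functions $\tau^{<\omega}\to\tau$. There are $2^\tau$ of them, and all lie in $V$. Put $r_\sigma(\sigma')=r(\sigma^\frown\sigma')$, and write $r_l$ for $r_{\langle l\rangle}$. Define $K^0_{k,r}=\lambda_k$, take intersections at limit stages, and let
$$K^{\alpha+1}_{k,r}=\{i\in K^\alpha_{k,r}:K^\alpha_{l,r_l}\in E_{k,i}\text{ whenever }\max(k,r(\emptyset))<l<\tau\}.$$
The set $K^\alpha_{k,r}\subseteq\lambda_k$ is computed in $V[\langle G_l:l\ge k\rangle]$, so it belongs to $V$. These sets eventually stabilize, at values $K^\infty_{k,r}$.

Suppose that $K^\infty_{k,r}$ is nonempty. Then, for all large $l$, the set $K^\infty_{l,r_l}$ is nonempty and $(K^\infty_{k,r},K^\infty_{l,r_l})\in\mathcal R_{k,l}$. Repeated use of $(**)$ gives an infinite descending sequence of ordinals.

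So every $K^\infty_{k,r}$ is empty. For $i<\lambda_k$, let $o(k,r,i)$ be the ordinal $\alpha$ such that $i\in K^\alpha_{k,r}\setminus K^{\alpha+1}_{k,r}$.

We now build a tree of sequences $\sigma\in\tau^{<\omega}$, together with $k_\sigma<\tau$ and $i_\sigma<\lambda_{k_\sigma}$. Start with $k_\emptyset=i_\emptyset=0$. Given $\sigma$ in the tree and $l>w(k_\sigma,i_\sigma)$, put $\sigma^\frown l$ in the tree and set $k_{\sigma^\frown l}=l$. Consider the sets
$$K^{\,o(k_\sigma,r,i_\sigma)}_{l,r_l}\qquad(r:\tau^{<\omega}\to\tau).$$
Choose $i_{\sigma^\frown l}<\lambda_l$ outside each of these sets that does not belong to $E_{k_\sigma,i_\sigma}$. This is possible because there are at most $2^\tau$ of them and $\lambda_l\in E_{k_\sigma,i_\sigma}$.

Let $r(\sigma)=w(k_\sigma,i_\sigma)$ for $\sigma$ in the tree, and $r(\sigma)=0$ elsewhere. Take $\sigma$ in the tree and let $\alpha=o(k_\sigma,r_\sigma,i_\sigma)$. By the definition of $o$, there is $l>r(\sigma)$ with $K^\alpha_{l,r_{\sigma^\frown l}}\notin E_{k_\sigma,i_\sigma}$. The point $i_{\sigma^\frown l}$ lies outside this set, so
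$$o(l,r_{\sigma^\frown l},i_{\sigma^\frown l})<o(k_\sigma,r_\sigma,i_\sigma).$$
Iterating gives an infinite descending sequence of ordinals, a contradiction. ∎

### 4.3 Construction of an antichain

Each system has size at most $\kappa$. By closing off, we may assume that $|\mathcal G|\le\kappa$. Choose a witnessing system for each triple in $\mathcal G$. Make the posets disjoint by tagging them with ordinals below $\kappa$; this preserves tameness. Let $P\subseteq H$ be their disjoint union.

If $p$ belongs to the system of $(k,Z,K)$, write $\theta(p)=\theta_k$, $I_p=I_p^K$ and $L_p=L_p^K$. We have the following facts.

- **(F1)** $I_p$ is closed under unions of at most $\lambda$ sets, and $I_p\subseteq I_q$ when $q\le p$. Consequently, if $q\le p$, $a\in I_q$ and $b\in L_q$, then $a\cup b\in L_p$.
- **(F2)** There is $N(p)\subseteq P$ of size at most $\tau$ such that $L_{p'}\subseteq L_p$ for all $p'\in N(p)$, and $\sup\{\theta(p'):p'\in N(p)\}=\lambda$.
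- **(F3)** $\{v\}\in L_p$ for all but at most $\lambda$ nodes $v$. Each $a\in L_p$ is avoided by $\kappa$ many nodes.

Here (F2) follows from Proposition 4.5. The first part of (F3) follows from that proposition and Lemma 4.4.

We apply Lemma 4.2 to a recursion along a club $C$. At stage $\gamma\in C$ we choose a node $v_\gamma$ and a nonempty set $\Gamma_\gamma\subseteq P$ of size at most $\lambda$. For $\beta\le\gamma$ in $C$, put
$$a_{\beta\gamma}=\{v_\xi:\xi\in C\cap[\beta,\gamma)\}.$$
Call $(p,c)$ a *task at $\gamma$* if $c\subseteq C$ is captured, $\beta=\min c<\max c=\gamma$, $p\in\Gamma_\beta$, and $|c|<\theta(p)$. There are at most $\lambda$ tasks at $\gamma$, since each such $c$ lies in $M_\gamma$.

For each task we also choose a condition $p[c]\in\Gamma_\gamma$. By convention, $p[\{\beta\}]=p$. The requirements at stage $\gamma$ are:

1. For every task $(p,c)$ with $\min c=\beta$, we have $a_{\beta\gamma}\in I_{p[c]}$, $\operatorname{ht}(p[c])\ge\gamma$, and $p[c]\le p[c\cap(\xi+1)]$ for all $\xi\in c\cap\gamma$.
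2. $N(p)\subseteq\Gamma_\gamma$ for all $p\in\Gamma_\gamma$.
3. The node $v_\gamma$ is higher than all earlier $v_\xi$ and extends none of them, and $\{v_\gamma\}\in L_p$ for all $p\in\Gamma_\gamma$.

Suppose that the requirements have been met below $\gamma$. We show that they can be met at $\gamma$.

**Tasks with $\gamma\in\operatorname{acc}(c)$.** The decreasing sequence
$$\langle p[c\cap(\xi+1)]:\xi\in c\cap(\beta,\gamma)\rangle$$
is definable from $c\cap\gamma$ and the construction below $\gamma$. So it lies in $M_\gamma$. Its heights are strictly increasing and cofinal in $\gamma$. By tameness it has a lower bound $p[c]$, which we may take of height at least $\gamma$. By (F1), $I_{p[c]}$ contains $a_{\beta\gamma}=\bigcup_{\xi\in c\cap\gamma}a_{\beta\xi}$.

**Claim.** *If $\beta\in C\cap\gamma$ and $p\in\Gamma_\beta$, then $a_{\beta\gamma}\in L_p$.*

Suppose first that $\gamma$ has an immediate predecessor $\xi$ in $C$. Let $q=p[\{\beta,\xi\}]\in\Gamma_\xi$. Then $q\le p$, $a_{\beta\xi}\in I_q$ and $\{v_\xi\}\in L_q$. So (F1) applies.

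Suppose now that $\gamma\in\operatorname{acc}(C)$. There is a captured set $c\subseteq C\cap[\beta,\gamma]$ of size $<\lambda$ with $\min c=\beta$ and $\gamma\in\operatorname{acc}(c)$. If $\operatorname{cf}\gamma=\omega$, use a cofinal $\omega$-sequence from $C\cap\gamma$ that lies in $M_\gamma$. If $\operatorname{cf}\gamma>\omega$, intersect a set given by (W) with $C\cap[\beta,\gamma]$ and add $\beta$.

Choose $p'\in N(p)\subseteq\Gamma_\beta$ with $\theta(p')>|c|$. Then $(p',c)$ is a task of the kind already treated. So $a_{\beta\gamma}\in L_{p'}\subseteq L_p$. This proves the claim.

**The remaining tasks.** Let $\xi=\max(c\cap\gamma)$ and $q=p[c\cap\gamma]\in\Gamma_\xi$. By the claim, $a_{\xi\gamma}\in L_q$. Choose $p[c]\le q$ of height at least $\gamma$ with $a_{\xi\gamma}\in I_{p[c]}$. Since $a_{\beta\xi}\in I_q$, requirement 1 holds.

**The choice of $\Gamma_\gamma$ and $v_\gamma$.** Take all the conditions $p[c]$ and one arbitrary member of $P$, and close under $N$ to obtain $\Gamma_\gamma$. By the claim with $\beta=\min C$, together with (F3), there are $\kappa$ many nodes that extend none of the earlier $v_\xi$. This is trivial when $\gamma=\min C$. By (F3) again, all but at most $\lambda$ of these nodes satisfy the rest of requirement 3.

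So the recursion succeeds at every stage, and $\{v_\gamma:\gamma\in C\}$ is an antichain of size $\kappa$ in $U$. This contradiction proves Theorem 4.1. ∎

## 5. The model for Theorem B

### 5.1 Preparation

Let $\langle\kappa_i:i<\tau\rangle$ be an increasing sequence of supercompact cardinals above $\tau$, and let $\lambda$ be its supremum. Put $\nu_0=\tau^+$, $\nu_{i+1}=\kappa_i$, and $\nu_i=(\sup_{j<i}\kappa_j)^+$ for limit $i$.

Force with the full-support iteration of the collapses $\operatorname{Col}(\nu_i,{<}\kappa_i)$, and call the resulting model $V$. In $V$, GCH holds and $\lambda=\tau^{+\tau}$. Moreover, each $\theta=\kappa_i$ has the following property.

> **(G)** In every extension of $V$ by a $\theta^+$-directed closed forcing, some $\theta$-closed forcing adds an elementary embedding of that extension into a transitive class, with critical point $\theta^+$.

This is the standard indestructible generic supercompactness of such iterations; see [CFM] and [Cu]. We recall the argument.

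Put $\mu=\kappa_{i+1}$. It is supercompact just before $\operatorname{Col}(\theta,{<}\mu)$ is forced. Let $D$ be the rest of the iteration after that collapse, followed by the given forcing. Then $D$ is $\mu$-directed closed. Take a sufficiently supercompact embedding $j$ with critical point $\mu$. The collapse $\operatorname{Col}(\theta,{<}j(\mu))$ absorbs $\operatorname{Col}(\theta,{<}\mu)*\dot D$ with a $\theta$-closed quotient, and forcing with this quotient lifts $j$ through $\operatorname{Col}(\theta,{<}\mu)$. The pointwise image of the $D$-generic filter has a lower bound in $j(D)$. Forcing below this bound is $\theta$-closed and completes the lifting.

### 5.2 Adding a frame

Work in $V$, with $\kappa=\lambda^+$ and $H=H(\kappa)$. We define posets $\mathbb A_\alpha$ for $\alpha\le\kappa^+$. At each stage $\xi$, bookkeeping provides an $\mathbb A_\xi$-name $\dot A_\xi$ for a subset of $\kappa$.

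A condition in $\mathbb A_\alpha$ is a pair $(s,p)$ such that:

- $s=\langle M_\beta:\beta\le\delta\rangle$, for some $\delta<\kappa$ called the *height*, satisfies the definition of a frame up to $\delta$. Every limit $\beta\le\delta$ is a limit point of a closed subset of $\beta+1$ of size $<\lambda$ that is captured by $s$.
- $p$ is a function with domain in $[\alpha]^{\le\lambda}$. Each $p(\xi)$ is a nonempty closed subset of $\delta+1$ captured by $s$.
- For $\xi\in\operatorname{dom}p$, the pair $(s,p{\restriction}\xi)$ belongs to $\mathbb A_\xi$ and forces $\dot A_\xi\cap\gamma\in M_\gamma$ for every $\gamma\in\operatorname{acc}(p(\xi))$.

A condition is strengthened by enlarging $\operatorname{dom}p$ and end-extending $s$ and each $p(\xi)$. As in Section 3, $\mathbb A_\xi$ is a complete suborder of $\mathbb A_\alpha$.

The height can be raised to any $\gamma>\delta$. Take a transitive $N\prec H$ of size $\lambda$ containing $M_\delta$ and $\gamma$, and put $M_\beta=N$ for $\delta<\beta\le\gamma$. Each limit ordinal in this interval has a club in $N$ of size $<\lambda$ lying above $\delta$, and this club is captured.

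For regular uncountable $\mu<\lambda$, let $\mathbb B_{\alpha,\mu}$ consist of the tuples $(s,p,t)$ where $(s,p)\in\mathbb A_\alpha$ has height $\delta$, say, and $t$ is a nonempty closed subset of $\delta+1$ of size $<\mu$ captured by $s$. The last coordinate is also ordered by end-extension.

Call $(s,p,t)$ *flat* if $\max t=\delta$ and, for every $\xi\in\operatorname{dom}p$, we have $\max p(\xi)=\delta$ and $(s,p{\restriction}\xi)$ decides the value of $\dot A_\xi\cap\delta$.

**Lemma 5.1.** *The flat conditions form a dense $\mu$-directed closed subset of $\mathbb B_{\alpha,\mu}$. Consequently, $\mathbb A_\alpha$ adds no $\lambda$-sequences of ordinals.*

*Proof.* The second assertion follows from the first: $\mathbb B_{\alpha,\mu}$ projects onto $\mathbb A_\alpha$ for every $\mu$, and $\lambda$ is singular.

*Closure.* Take a directed set of fewer than $\mu$ flat conditions, and let $\delta$ be the supremum of their heights. If $\delta$ is attained, their coordinatewise union is a flat lower bound.

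Otherwise, form the union of the $t$-coordinates. For each $\xi$ in one of the domains, form the union of the sets $p(\xi)$ and the union of the decided initial segments of $\dot A_\xi$. Choose $M_\delta$ to contain $\delta$, all earlier models, and these at most $\lambda$ sets. Add $\delta$ on top of each of the closed sets. The new $t$-coordinate witnesses the requirement on $s$ at $\delta$. Induction on $\xi$ shows that the result is a flat condition, and it is a lower bound.

*Density.* We use induction on $\alpha$, for all $\mu$ simultaneously. We first show that, given $(s,p)\in\mathbb A_\alpha$ and $\gamma<\kappa$, some extension decides $\dot A_\xi\cap\gamma$ for all $\xi\in\operatorname{dom}p$.

This is trivial if $p$ is empty. If $\operatorname{dom}p\subseteq\alpha'+1$ for some $\alpha'<\alpha$, it holds because $\mathbb A_{\alpha'}$ adds no $\lambda$-sequences.

Otherwise $\alpha$ is a limit ordinal of cofinality $\nu<\lambda$. Fix an increasing cofinal sequence $\langle\alpha_i:i<\nu\rangle$ and a regular $\mu'\in(\nu,\lambda)$. Build a decreasing sequence of flat conditions $d_i\in\mathbb B_{\alpha_i,\mu'}$ of height at least $\gamma$, with $d_i$ extending $(s,p{\restriction}\alpha_i)$. At stage $i$, take the lower bound of the earlier conditions described above, append the remaining part of $p{\restriction}\alpha_i$, and apply the induction hypothesis. A lower bound of all the $d_i$ is as required.

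Now, below any condition in $\mathbb B_{\alpha,\mu}$, build a decreasing sequence $(s_n,p_n,t_n)$ with strictly increasing heights $\delta_n$. Arrange that $t_n$ and all $p_n(\xi)$ have maximum $\delta_n$, and that $(s_{n+1},p_{n+1})$ decides $\dot A_\xi\cap\delta_n$ for all $\xi\in\operatorname{dom}p_n$. Since $\dot A_\xi$ is an $\mathbb A_\xi$-name, the restriction to $\xi$ already makes this decision. The limit construction from the closure argument gives a flat lower bound. ∎

Since $\kappa^\lambda=\kappa$, the $\Delta$-system lemma shows that $\mathbb A=\mathbb A_{\kappa^+}$ is $\kappa^+$-cc. It has size $\kappa^+$, so it preserves cofinalities and GCH. The bookkeeping can be arranged to treat every subset of $\kappa$ in the final extension $W$.

By Lemma 5.1, $H(\kappa)^W=H$. So the generic sequence $\langle M_\delta:\delta<\kappa\rangle$ is a frame in $W$. It satisfies (W) by definition, and the generic clubs witness (D).

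### 5.3 Verification of (C)

A $\theta$-system is also a $\theta'$-system for every smaller regular uncountable $\theta'$. So it suffices to treat cardinals $\theta$ satisfying (G). Put $\mu=\theta^+$.

In $W$, fix an unbounded $Z\subseteq\kappa$ and a family $\mathcal A=\{B_\zeta:\zeta<\kappa\}$. Write $B^1=B$ and $B^0=\kappa\setminus B$. For $\eta<\theta$, $\sigma\in\kappa^\eta$ and $\varepsilon\in2^\eta$, put
$$Z(\sigma,\varepsilon)=Z\cap\bigcap_{i<\eta}B_{\sigma(i)}^{\varepsilon(i)}.$$

Let $\mathbb T\in W$ be the poset of nonempty captured sets of size $<\mu$, ordered by end-extension. Since $\mathbb B_{\kappa^+,\mu}$ is dense in $\mathbb A*\dot{\mathbb T}$, any $\mathbb T$-extension of $W$ is a $\mu$-directed closed extension of $V$.

Work in such an extension. The generic object for $\mathbb T$ is a cofinal subset of $\kappa$ whose proper initial segments have size $<\mu$, and no sequences of length $<\mu$ have been added. So there is an increasing cofinal map $f:\mu\to Z$. By (G), some $\theta$-closed poset adds an embedding $j$ with critical point $\mu$.

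By recursion on length, assign to each $\sigma\in\kappa^{<\theta}$ a condition in that poset, decreasing along extensions of $\sigma$. Make the condition for $\sigma^\frown\zeta$ decide whether $\mu\in j(f^{-1}[B_\zeta])$. Let $\Sigma(\sigma)\in2^{\operatorname{dom}\sigma}$ record the decisions made along $\sigma$.

Then $\sigma\subseteq\sigma'$ implies $\Sigma(\sigma)\subseteq\Sigma(\sigma')$. Moreover, the condition for $\sigma$ forces that $\mu\in j(f^{-1}[Z(\sigma,\Sigma(\sigma))])$. So $f^{-1}[Z(\sigma,\Sigma(\sigma))]$ is unbounded in $\mu$, and $Z(\sigma,\Sigma(\sigma))$ is unbounded in $\kappa$.

Back in $W$, let $\dot\Sigma$ be a $\mathbb T$-name for such a function, and let
$$P=\{(t,\sigma,\varepsilon):t\in\mathbb T,\ \sigma\in\kappa^{<\theta},\ t\Vdash\dot\Sigma(\sigma)=\varepsilon\},$$
ordered by coordinatewise end-extension. Put $\operatorname{ht}(t,\sigma,\varepsilon)=\max t$ and $Z_{(t,\sigma,\varepsilon)}=Z(\sigma,\varepsilon)$.

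These sets are unbounded, and they shrink as conditions are strengthened. Heights can be raised arbitrarily. Each $B_\zeta$ is densely decided: append $\zeta$ to $\sigma$ and strengthen $t$ to decide the new value of $\dot\Sigma$.

Finally, consider a decreasing sequence $\langle(t_i,\sigma_i,\varepsilon_i):i<\eta\rangle\in M_\delta$ of limit length $\eta<\theta$, with strictly increasing heights cofinal in $\delta$. Then $t=\bigcup_it_i\cup\{\delta\}$ is captured and has size $<\mu$. So $(t,\bigcup_i\sigma_i,\bigcup_i\varepsilon_i)$ belongs to $P$ and is a lower bound. Thus $P$ is $\theta$-tame, and (C) holds.

**Proof of Theorem B.** In $W$, GCH holds and the generic frame satisfies (W), (D) and (C). The first two properties give $\square^*_\lambda$ and $\diamondsuit^+(\lambda^+)$. By Theorem 4.1, there are no $\lambda^+$-Souslin trees. ∎
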